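# The BCOV invariant of Calabi–Yau complete intersections in toric varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fang, Lu and Yoshikawa computed the BCOV invariant for certain families of Calabi–Yau threefolds with one modulus. We give a closed formula for the threefolds attached to every four-dimensional reflexive polytope, with any number of moduli. For Batyrev–Borisov mirror pairs, we prove the conjecture that its growth at a large complex structure limit is given by $c_{n-1}$ of the mirror. We deduce genus one mirror symmetry for all Calabi–Yau complete intersections in projective space.

## 1. Introduction

A Calabi–Yau manifold is a connected complex projective manifold with trivial canonical bundle. We write $\tau(X)$ for its BCOV invariant, predicted in [BCOV] and constructed in [FLY] for threefolds and in [EFM2] in general. Throughout, $\chi$ is the Euler characteristic of a smooth fibre, $\|\cdot\|$ is the $L^2$ norm, and $C$ is a positive constant depending only on the family.

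### Previous results

The main theorem of [FLY] computes $\tau$ for families of threefolds over $\mathbb P^1$ with $h^{1,2}=1$, in which every singular fibre but one has a single node. It applies to the mirror quintic. To my knowledge, the best later results are as follows.

- **Genus one mirror symmetry.** Among complete intersections of dimension at least three, it is known for hypersurfaces in projective space (Eriksson–Freixas i Montplet–Mourougane [EFM3], using Zinger [Zi]) and for two cubics in $\mathbb P^5$ (Eriksson–Pochekai [EP], using Popa [Po]).
- **Several moduli.** Formulas exist for Borcea–Voisin threefolds [Yo] and for hypersurfaces in Fano manifolds [EFM3]. For a general family, [EFM3] determines $\tau$ only up to an unknown rational function, the holomorphic ambiguity. Related recent work treats surfaces [AE] and Landau–Ginzburg models [TY].
- **Asymptotics.** Along a degeneration, $\log\tau\sim\kappa\log|t|^2$. The coefficient $\kappa$ has been expressed through normal crossings models [EFM2] and through vanishing cycles [EF]. At a large complex structure limit with polarized mirror $(Y,H)$, mirror symmetry predicts $12\kappa=(-1)^{n+1}\int_Yc_{n-1}(Y)H$. The introduction of [EFM2] states this conjecture and describes it as out of reach even for Batyrev's mirrors.

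### A closed formula for all toric hypersurface threefolds

Let $\Delta\subset M_{\mathbb R}$ be a four-dimensional reflexive polytope, and let $V$ be the space of Laurent polynomials $f=\sum_{m\in\Delta\cap M}a_mx^m$. For nondegenerate $f$, the closure $X_f$ of $\{f=0\}$ in a maximal projective crepant partial resolution of the toric variety of $\Delta$ is a Calabi–Yau threefold [Ba]. It has the volume form $\eta_f=\operatorname{Res}\frac1f\frac{dx}{x}$.

Let $\Gamma$ run over the nonempty faces of $\Delta$, including $\Delta$. Let $\Gamma^*$ be the dual face, $\operatorname{Vol}$ the normalized volume (equal to $1$ for a point and for $\emptyset$), and $\ell$ the number of relative interior lattice points. We use three kinds of factors.

- $E_\Gamma(f)$ is the principal determinant [GKZ] of the truncation $f_\Gamma$. This is the resultant of $f_\Gamma$ and its logarithmic derivatives, normalized to have degree $(\dim\Gamma+1)\operatorname{Vol}\Gamma$.
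- $G_\Gamma=|a_v|^{-2}$ for a vertex $\Gamma=v$, and $G_\Gamma=|\operatorname{disc}f_\Gamma|$ for an edge. For a 2-face, $G_\Gamma$ is the Gram determinant of the holomorphic forms $\operatorname{Res}\frac{x^m}{f_\Gamma}\frac{dx}x$ on the curve $f_\Gamma=0$, with $m$ interior to $\Gamma$.
- $G$ is a Weil–Petersson determinant. Let $\xi_1,\dots,\xi_g$ be the following operators on $V$: the identity, the four $x_i\partial_i$, and $x^m(1+\partial_\rho)$ for each lattice point $m$ interior to a facet with primitive inner normal $\rho$. Here $\partial_\rho x^{m'}=\langle m',\rho\rangle x^{m'}$. Put $h=\dim V-g$ and complete the $\xi_if$ to a basis by $v_1,\dots,v_h$. Then
$$G(f)=\frac{\det\big(-\partial_{v_i}\bar\partial_{v_j}\log\|\eta_f\|^2\big)}{|\det(v_1,\dots,v_h,\xi_1f,\dots,\xi_gf)|^2}.$$

**Theorem 1.** *For every four-dimensional reflexive polytope and all nondegenerate $f$,*
$$\tau(X_f)=C\,\|\eta_f\|^{6+2h+\chi/6}\,G(f)\prod_{\dim\Gamma\le2}G_\Gamma(f)^{\ell(\Gamma^*)}\prod_\Gamma|E_\Gamma(f)|^{(-1)^{\dim\Gamma}\operatorname{Vol}(\Gamma^*)/3}.$$

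There is no hypothesis on Hodge numbers or on singular fibres, and the ambient variety may be singular. For the mirror quintic this is the formula of [FLY]. For the mirror of the octic in $\mathbb P(1,1,2,2,2)$, the factor $|\operatorname{disc}f_\Gamma|^2$ of the edge of length two has total exponent $\frac32+\frac16(-16+12-3+3)=\frac56$, the value found on physical grounds in [COFKM].

### The large complex structure limit

Let $P$ be a projective simplicial toric variety of dimension $n+r$, with primitive ray generators $b_i\in M$ and toric divisors $D_i$, $i\in I$. Let $I=I_1\sqcup\dots\sqcup I_r$ be a partition such that each $L_j=\sum_{i\in I_j}D_i$ is Cartier and nef. Let $Y\neq\emptyset$ be a general complete intersection of the $L_j$. Its Batyrev–Borisov mirror [BB] is
$$Z_a=\{f_1=\dots=f_r=0\},\qquad f_j=1-\sum_{i\in I_j}a_ix^{b_i},\qquad \eta=\operatorname{Res}\frac{1}{f_1\cdots f_r}\frac{dx}x .$$
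The sum $\nabla$ of the Newton polytopes $\nabla_j$ of the $f_j$ is reflexive.

A *smooth mirror model* is a projective crepant toric partial resolution of the toric variety of $\nabla$ in which the closure $X_a$ of a nondegenerate $Z_a$ is connected and avoids the singular locus. Then $X_a$ is a Calabi–Yau manifold with volume form $\eta$. For $n\le3$, such a model exists whenever $Z_a$ is connected [Ba, BB].

**Theorem 2.** *Suppose a smooth mirror model exists and $Y$ avoids $\operatorname{Sing}P$. Let $H=\sum\lambda_iD_i$ be ample, with $\lambda_i\in\mathbb Z$, and let $a_i=c_it^{\lambda_i}$ with $c_i\in\mathbb C^*$. Then $\chi=(-1)^n\chi(Y)$ and*
$$\lim_{t\to0}\frac{\log\tau(X_a)}{\log|t|^2}=\frac{(-1)^{n+1}}{12}\int_Yc_{n-1}(Y)\,H .$$

If $Y$ meets $\operatorname{Sing}P$, the proof gives the same formulas with stringy Chern classes.

### Genus one mirror symmetry

Now let $P=\mathbb P(w_1,\dots,w_m)$ be well formed, with $m=n+r+1$ and $n\ge2$. Put $d_j=\sum_{i\in I_j}w_i$. The Cartier condition says that every $w_i$ divides every $d_j$. Assume $Y$ avoids $\operatorname{Sing}P$. The mirror $X_z$ depends only on $z=\prod a_i^{w_i}$. Put
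$$z_c=\frac{\prod w_i^{w_i}}{\prod d_j^{d_j}},\qquad c_Y=\int_Yc_{n-1}(Y)\,c_1(\mathcal O(1)),\qquad \epsilon_n=\begin{cases}0&n\text{ odd},\\1&n\text{ even}.\end{cases}$$
Let $\theta=z\,d/dz$ act by the Gauss–Manin connection, and let $\eta_k\in H^{n-k,k}(X_z)$ be the class of $\theta^k\eta$.

**Theorem 3.** *Suppose that all $w_i=1$, or that $n\le 3$. Then a smooth mirror model exists, and the following hold.*

*(a) For $z\ne0,z_c$,*
$$\tau(X_z)=C\,\|\eta\|^{\chi/6}\Big(|z|^{c_Y/6}\,|1-z/z_c|^{(n+1-3\epsilon_n)/12}\prod_{0\le k<n/2}\|\eta_k\|^{2(n-2k)}\Big)^{(-1)^{n+1}}.$$

*(b) Suppose all $w_i=1$. Let $Q$ be the mirror coordinate, $N_1^d$ the genus one Gromov–Witten invariants of $Y$, and $F_1^A=-\frac{c_Y}{24}\log Q+\sum_{d\ge1}N_1^dQ^d$. Let $\tilde\eta_k$ be the sections with unipotent triangular period matrix (§6). Then near $z=0$,*
$$\tau(X_z)=C\,\big|\exp\big((-1)^nF_1^A\big)\big|^4\,\|\tilde\eta_0\|^{\chi/6}\prod_{k=0}^n\|\tilde\eta_k\|^{2(-1)^{n+1}(n-k)}.$$

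Part (b) is the BCOV conjecture in the form proved in [EFM3] and [EP], now for every multidegree. Part (a) includes the mirrors of the weighted threefolds of degrees 6, 8 and 10, left open in [FLY, Remark 12.11]. As in those papers, we do not determine the constants $C$.

## 2. Two formulas for degenerations

For a positive function $\phi$ on a punctured disc, put $\operatorname{sl}\phi=\lim_{t\to0}\log\phi/\log|t|^2$. Write $\lambda(\cdot)$ for the determinant of cohomology. We use two systems of weights $m_p$:

- (I) $m_p=(-1)^pp$ for $0\le p\le n$;
- (II) $n=3$ and $(m_0,\dots,m_3)=(-3,1,0,0)$.

We quote three facts.

**(F1)** [FLY, §§3–4; EFM2, §5]. In a smooth projective family with a Kähler form on the total space, $\tau=C\mathcal A\prod_p\tau(\Omega^p)^{m_p}$. Here $\tau(\Omega^p)$ is the analytic torsion, and
$$\log\mathcal A=\tfrac{\chi}{12}\log\|\eta\|^2-\tfrac1{12}\int_X\log|\eta|^2\,c_n(X),$$
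where $|\eta|$ is the pointwise norm of a volume form. If $\eta$ varies holomorphically and $\sigma$ is a holomorphic frame of $\bigotimes\lambda(\Omega^p)^{m_p}$, then
$$u_\sigma=\log\tau+\log\|\sigma\|^2-\tfrac\chi{12}\log\|\eta\|^2$$
is pluriharmonic. The statements for (I) and (II) are equivalent by Serre duality.

**(F2)** [Sc, St]. On sectors near a puncture, Hodge norms and flat norms are comparable up to powers of $|\log|t||$. For a semistable degeneration, the bundles $R^q\pi_*\Omega^p_{\mathcal X/S}(\log)$ are the canonical extensions, and frames of their determinants have slope $0$ (see also [EFM2, Theorem C]).

**(F3)** [EFM2, Theorem B]. If the total space is smooth and the special fibre has one ordinary double point and no other singularity, then $\operatorname{sl}\tau=(-1)^{n+1}(n+1-3\epsilon_n)/24$.

Let $\pi:\mathcal X\to S$ be a map from a projective manifold onto a curve, whose general fibre is a Calabi–Yau $n$-fold. Let $t$ be a coordinate at $0\in S$, and let $\eta$ be a meromorphic family of volume forms. Let $B$ be the divisor of $\eta\wedge dt$ near $X_0$. It is supported on $X_0$. The *Kähler extension* of $\lambda(\Omega^p)$ is
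$$\Lambda_p=\bigotimes_{j\le p}\lambda\big(\Omega^j_{\mathcal X}\otimes\pi^*K_S^{p-j}\big)^{(-1)^{p-j}}.$$
Put $\Lambda=\bigotimes\Lambda_p^{m_p}$.

For a virtual bundle $W$ of rank $n$, put $\Theta(W)=\operatorname{Td}(W)\sum m_p\operatorname{ch}\wedge^pW^\vee$. Its part of degree $n+1$ is
$$\Theta_{n+1}=-\tfrac1{12}c_1c_n+\beta c_{n+1}\tag{1}$$
for a universal constant $\beta$. In case (I) this follows from the identity $\Theta=-c_{n-1}+\frac n2c_n-\frac1{12}c_1c_n+\cdots$ for genuine bundles [BCOV, p. 374]. That identity also gives the lower degree terms for virtual bundles. In case (II), (1) is Hirzebruch's formula $\chi(\Omega^1)-4\chi(\mathcal O)=-(c_1c_3+2c_4)/12$ for fourfolds, so $\beta=-1/6$.

The next statement is a variant of [EFM1, Corollary 4.9].

**Proposition 4.** *If $\sigma$ is a frame of $\Lambda$ near $0$, then*
$$u_\sigma=\Big(\beta\,\big(\chi-\chi(X_0)\big)-\tfrac1{12}B\cdot c_n(\mathcal X)\Big)\log|t|^2+O(1).$$

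*Proof.* Pass to a resolution of the Gauss map. There the relative tangent bundle extends to a subbundle $U$ of $T=T\mathcal X$. Put $x=c_1(T/U)$. Let $R$ be the zero divisor over $0$ of the section $dt$ of $(T/U)^\vee$.

By [FLY, Theorem 5.4], the logarithm of the squared Quillen norm of a frame of $\Lambda_p$ equals, up to $O(1)$, $\log|t|^2$ times
$$\int_R\operatorname{Td}(U)\sum_{j\le p}(-1)^{p-j}\,\frac{\operatorname{Td}(x)-e^{-(p-j)x}}{x}\operatorname{ch}\Omega^j_{\mathcal X}.$$
The sum of these with weights $m_p$ is $\int_R\big(\Theta_{n+1}(T-1)-\Theta_{n+1}(U)\big)/x$, the division being formal. By (1) and $c(T)=(1+x)c(U)$, it equals
$$(\beta-\tfrac1{12})\,R\cdot c_n(U)-\tfrac1{12}R\cdot c_1(T)c_{n-1}(U).$$
Near the fibre we have $x=-R$ and $c_1(T)=-B$. So the last term is $-\frac1{12}B\cdot x\,c_{n-1}(U)$.

Since $|\eta|=|\eta\wedge dt|/|dt|$, the fibre integral estimate [FLY, Lemma 5.8] gives
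$$\log\mathcal A-\tfrac\chi{12}\log\|\eta\|^2=\tfrac1{12}(R-B)\cdot c_n(U)\,\log|t|^2+O(1).$$
Add the two contributions. The result follows from $c_n(U)+xc_{n-1}(U)=c_n(T)$ and the localized top Chern class formula $R\cdot c_n(U)=\chi-\chi(X_0)$ [Fu, Example 14.1.5]. ∎

Now let $X_0=\sum F_i$ be reduced with simple normal crossings, and write $B=\sum\nu_iF_i$. Let $F_J^\circ$ be the set of points lying on exactly the components $F_i$ with $i\in J$. Integration in local coordinates gives $\operatorname{sl}\|\eta\|^2=\min\nu_i$. We need the following short form of the normal crossings formula of [EFM2].

**Proposition 5.** *In this situation,*
$$12\operatorname{sl}\tau-\chi\operatorname{sl}\|\eta\|^2=\sum_{i<j}\chi(F_{ij}^\circ)-\sum_i\nu_i\,\chi(F_i^\circ).$$

*Proof.* Use the weights (I). Put $W=T\mathcal X-\pi^*TS$ and $W'=T\mathcal X(-\log X_0)-\pi^*TS(-0)$. Define $\Lambda'$ like $\Lambda$, using forms with logarithmic poles along $X_0$ and $0$.

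The bundles $\Lambda$ and $\Lambda'$ agree away from $0$, and frames of $\Lambda'$ have slope $0$ by (F2). Hence a frame $\sigma$ of $\Lambda$ has $\operatorname{sl}\|\sigma\|^2=\deg\Lambda'-\deg\Lambda$. By Grothendieck–Riemann–Roch this is $\int\big(\Theta(W')\operatorname{Td}(W-W')-\Theta(W)\big)$.

We have $c(W-W')=\prod(1+F_i)/(1+X_0)$, so $\operatorname{Td}(W-W')=1+\frac1{12}\sum_{i<j}F_iF_j+\cdots$. The class $c_n(W')-c_n(W)$ is supported on $X_0$, where $c_1(W)=c_1(W')=-B$. Logarithmic Gauss–Bonnet gives
$$F_iF_j\,c_{n-1}(W')=\chi(F_{ij}^\circ),\qquad F_i\,c_n(W')=\chi(F_i^\circ),\qquad \int\big(c_{n+1}(W')-c_{n+1}(W)\big)=\chi-\chi(X_0).$$
Therefore
$$\operatorname{sl}\|\sigma\|^2=-\tfrac1{12}\sum_{i<j}\chi(F_{ij}^\circ)+\tfrac1{12}\sum_i\nu_i\chi(F_i^\circ)-\tfrac1{12}B\cdot c_n(\mathcal X)+\beta\big(\chi-\chi(X_0)\big).$$
Subtract this from Proposition 4. ∎

By semistable reduction, $\operatorname{sl}\tau$ therefore exists for every algebraic degeneration.

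## 3. Proof of Theorem 1

We use the weights (II). The crepant ambient fourfold has only isolated terminal Gorenstein quotient singularities [Ba]. Each singular point $o$ is a torus fixed point lying over a vertex $v(o)$ of $\Delta$.

Let $\tilde P$ be a projective toric resolution which is an isomorphism away from these points. Let $L$ be the line bundle of $\Delta$, and write $K_{\tilde P}+L=\sum_oB_o$ with $B_o$ exceptional over $o$. Let $r_o$ be the order of the local group at $o$. Let $b_o$ and $k_o$ be the numbers of toric divisors and of fixed points of $\tilde P$ over $o$. A nondegenerate $X_f$ misses the exceptional locus.

### Step 1. The singular points

We claim that
$$\tfrac16(k_o-r_o)-\tfrac1{12}B_o\cdot c_3(\tilde P)=b_o.\tag{2}$$
Let $P_o$ be obtained from $\tilde P$ by contracting the locus over $o$. On a projective simplicial toric fourfold, $4\chi(\mathcal O)-\chi(\Omega^1)$ is the number of rays. By Kawasaki's Riemann–Roch theorem [Ka], on $P_o$ this number is
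$$\tfrac1{12}(2c_4+c_1c_3)+\frac1{r_o}\sum_{g\ne1}\frac{4-\operatorname{tr}g}{\det(1-g)}.$$
By [MS] the singularity has type $\frac1{r_o}(1,-1,a,-a)$ with $a$ prime to $r_o$. So the last term is
$$\frac2{r_o}\sum_{\zeta^{r_o}=1,\ \zeta\ne1}|1-\zeta|^{-2}=\frac{r_o^2-1}{6r_o}.$$
Passing to $\tilde P$ removes this term, adds $b_o$ rays, and increases $c_4$ by $k_o-1/r_o$. It changes $c_1c_3$ by $-B_o\cdot c_3(\tilde P)$, because on both varieties $c_3$ is the sum of the invariant curves. Subtracting gives (2).

### Step 2. Frames

For a vector bundle $\mathcal F$ on $\tilde P$, or on a toric divisor $D_\rho$, multiplication by $f$ gives
$$\lambda(\mathcal F|_{X_f})=\lambda(\mathcal F)\otimes\lambda(\mathcal F\otimes L^{-1})^{-1}.$$
The right side does not depend on $f$. We call its nonzero elements *constant frames*. They are compatible with exact sequences in $\mathcal F$.

Let $\sigma_0$ and $\sigma_1$ be constant frames of $\lambda(\mathcal O_X)$ and $\lambda(\Omega^1_X)=\lambda(\Omega^1_{\tilde P}|_X)\otimes\lambda(L^{-1}|_X)^{-1}$. Put $\sigma=\sigma_0^{-3}\sigma_1$.

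### Step 3. The $L^2$ norms

We use a standard toric fact. If a nef line bundle $L$ has polytope $\Gamma$ and $k>0$, then $L^{-k}$ has cohomology only in degree $\dim\Gamma$. There it is dual to the span of the relative interior lattice points of $k\Gamma$. In particular $\|\sigma_0\|=C\|\eta_f\|$, and $L^{-1}|_X$ has only the cohomology $H^3=(V/\mathbb Cf)^\vee$.

Put $X_\rho=X\cap D_\rho$. Use the conormal sequence and the residue sequence $0\to\Omega^1_{\tilde P}\to M\otimes\mathcal O\to\bigoplus\mathcal O_{D_\rho}\to0$. In low degrees they give
$$0\to M_{\mathbb C}\to\bigoplus H^0(\mathcal O_{X_\rho})\to H^{1,1}(X)\to0.\tag{3}$$
Trivialize $K_X$ by $\eta_f$. The Serre duals of the remaining parts are
$$0\to H^0(T\tilde P|_X)\to V/\mathbb Cf\to H^{2,1}(X)\to\bigoplus H^{2,1}(X_\rho)\to0,\tag{4}$$
$$0\to M^\vee_{\mathbb C}\to H^0(T\tilde P|_X)\to\bigoplus H^0(K_{X_\rho})\to0.\tag{5}$$
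The form $\eta_f$ is the residue of a fixed section of $K_{\tilde P}\otimes L$. So duality on $X$ is induced by duality on $\tilde P$, and constant frames correspond to monomial bases.

Only facet normals $\rho$ contribute to (5). The monomial basis lifts to the vector fields $x^m\partial_\rho$, with $m$ interior to the facet. Hence the vectors $\xi_if$ form a basis of the kernel of $V\to H^{2,1}(X)$. This map is the Kodaira–Spencer map contracted with $\eta_f$. The Weil–Petersson metric is $-\partial\bar\partial\log\|\eta_f\|^2$, so the induced frame of the determinant of the image has squared norm $C\|\eta_f\|^{2h}G(f)$.

The sequence (3) consists of flat maps. The last map of (4) comes from a morphism of polarized variations of Hodge structure, which splits orthogonally. Two polarizations of a variation give proportional metrics on the determinant of each Hodge bundle. So, up to a constant, the remaining terms can be measured on the $X_\rho$ themselves.

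Let $\Gamma$ be the polytope of $L|_{D_\rho}$. For a facet, only the frame $1\in H^0(\mathcal O_{X_\rho})$ remains. If $\dim\Gamma\le2$, the constant frame of $\lambda(\mathcal O_{X_\rho})$ has squared norm $C\,G_\Gamma$:

- For a 2-face, $X_\rho$ is ruled over the curve $f_\Gamma=0$, and the frame is the wedge of the monomial 1-forms.
- For an edge, write $f_\Gamma=a_0+\dots+a_lx^l$, with roots $x_i$. Then $H^0(\mathcal O_{X_\rho})=\mathbb C[x]/(f_\Gamma)$. The element $x^k$ pairs with the interior monomial $x^j$ to give $\sum_i x_i^{k+j-1}/f_\Gamma'(x_i)$. This is $0$ if $k+j<l$ and $1/a_l$ if $k+j=l$. So the frame is $\pm a_l^{l-1}\,1\wedge x\wedge\dots\wedge x^{l-1}$, of squared norm $|\operatorname{disc}f_\Gamma|$.
- For a vertex $v$, $X_\rho$ is empty. The complex is $\mathbb C\xrightarrow{a_v}\mathbb C$, and the frame is $1/a_v$.

The number of rays with a given $\Gamma$ is $\ell(\Gamma^*)$, plus $\sum_{v(o)=\Gamma}b_o$ if $\Gamma$ is a vertex. Altogether,
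$$\|\sigma\|^{-2}=C\,\|\eta_f\|^{6+2h}\,G\prod_{\dim\Gamma\le2}G_\Gamma^{\ell(\Gamma^*)}\prod_o|a_{v(o)}|^{-2b_o}.\tag{6}$$

### Step 4. Singularities along a pencil

Let $f+tf'$ be a general line in $V$. The total space $\mathcal X\subset\tilde P\times\mathbb P^1$ is the blow-up of a smooth base locus disjoint from the $B_o$. By the conormal sequence of $\mathcal X$, $\sigma$ is a frame of $\Lambda$ at every finite point $t_0$. Write $\operatorname{ord}$ for the order at $t_0$. Then
$$B\cdot c_3(\mathcal X)=\sum_o\big(B_o\cdot c_3(\tilde P)\big)\operatorname{ord}a_{v(o)}.$$

Let $Z_\Gamma$ be the zero set of $f_\Gamma$ in the torus of dimension $\dim\Gamma$. The principal determinant is the Euler discriminant [Es]. This means that, on a general line,
$$\chi(Z_{\Gamma,\mathrm{gen}})-\chi(Z_{\Gamma,t_0})=(-1)^{\dim\Gamma-1}\operatorname{ord}E_\Gamma .$$
An orbit lying over $\Gamma$ meets the fibre in $Z_\Gamma$ times a torus, so only orbits of dimension $\dim\Gamma$ contribute to Euler characteristics. Their number is $\operatorname{Vol}\Gamma^*$, plus $\sum_{v(o)=\Gamma}(k_o-r_o)$ if $\Gamma$ is a vertex.

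Proposition 4, with $\beta=-1/6$, and (2) now show that
$$\Phi=u_\sigma-\tfrac16\sum_\Gamma(-1)^{\dim\Gamma}\operatorname{Vol}(\Gamma^*)\log|E_\Gamma|^2-\sum_ob_o\log|a_{v(o)}|^2$$
is bounded near $t_0$. By (F1), $\Phi$ extends to a harmonic function on the whole affine line.

Scaling $f$ by $c$ changes $\Phi$ by a fixed multiple of $\log|c|$, and $f'$ is nondegenerate. Hence $\Phi=O(\log|t|)$ at infinity, so $\Phi$ is constant on the line. This holds for all general lines, so $\Phi$ is constant. Substituting (6) proves Theorem 1. ∎

## 4. A tropical formula for the slope

Motivic integration was linked to $\tau$ by Fu and Zhang [FZ]. Here we use it to evaluate Proposition 5 without constructing a semistable model. The toric computation is in the spirit of [NPS].

Let $T$ be a torus of dimension $n+r$, with character lattice $M$ and dual lattice $N$. Let $f_j=\sum_mc_{jm}t^{\lambda_{jm}}x^m$ for $1\le j\le r$, with $c_{jm}\ne0$ and $\lambda_{jm}\in\mathbb Z$. For $v\in N_{\mathbb R}$, put
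$$\mu_j(v)=\min_m\big(\lambda_{jm}+\langle m,v\rangle\big),\qquad\varphi=-\sum_j\mu_j .$$
Divide $N_{\mathbb R}$ into the relatively open cells $A$ on which the sets of minimizing monomials are constant. Assume the following.

1. For each cell $A$, the minimizing terms of the $f_j$, at $t=1$, cut out a smooth complete intersection in $T$, possibly empty. Write it as $Z_A\times(\mathbb C^*)^{\dim A}$.
2. The origin is interior to the sum of the Newton polytopes. Thus $\varphi$ grows linearly.
3. The family $\{f_1=\dots=f_r=0\}$ is birational over the $t$-line to a projective family of Calabi–Yau $n$-folds, on which the residue $\eta$ is a volume form.

Using lattice measure on each cell, define for $\varepsilon>0$
$$\Xi(\varepsilon)=\sum_A\chi(Z_A)\,\varepsilon^{\dim A}\int_Ae^{-\varepsilon\varphi}.$$

**Theorem 6.** *We have $\operatorname{sl}\|\eta\|^2=\inf\{\varphi(v):v\in A,\ Z_A\neq\emptyset\}$, and*
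$$\Xi(\varepsilon)=\chi+\big(12\operatorname{sl}\tau-\chi\operatorname{sl}\|\eta\|^2\big)\,\varepsilon+O(\varepsilon^2).$$

*Proof.* A base change of degree $k$ multiplies slopes by $k$ and replaces $\Xi(\varepsilon)$ by $\Xi(k\varepsilon)$. So we may assume that there is a semistable model and that all vertices of cells lie in $N$.

Put $\omega=\eta\wedge dt/t$. For a variety $Z$, write $[Z]=\sum(-1)^k\dim\operatorname{gr}_F^pH_c^k(Z)\,y^p$. This polynomial has value $\chi(Z)$ at $y=1$. If $Z\neq\emptyset$, it has degree $\dim Z$ and positive leading coefficient.

Take any smooth birational model, proper over a neighbourhood of $t=0$, on which the divisors of $t$ and $\omega$ lie in a simple normal crossings divisor $\bigcup F_i$. Put $e_i=\operatorname{ord}_{F_i}t$ and $\nu_i=1+\operatorname{ord}_{F_i}\omega$. Horizontal components have $\nu_i\ge1$. Define
$$\zeta(q)=\sum_{F_J^\circ\subset\{t=0\}}[F_J^\circ]\prod_{i\in J}\frac{(y-1)\,y^{-\nu_i}q^{e_i}}{1-y^{-\nu_i}q^{e_i}}.$$
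For large integers $s$, $\zeta(y^{-s})$ is, up to a fixed normalization, the motivic integral of $t^s\omega$ over the arcs centred on $t=0$. By the change of variables formula [DL], $\zeta$ does not depend on the model.

Now choose a smooth projective subdivision of the fan of cones over the cells in $N_{\mathbb R}\times\mathbb R_{\ge0}$. Let $\mathcal Y$ be the closure of the family in the resulting toric variety. By assumption 1, $\mathcal Y$ is smooth and transversal to the orbits near $t=0$. The ray through a primitive vector $(v,e)$ has $e_i=e$ and $\nu_i=e\varphi(v/e)$, extended by continuity to $e=0$.

Let $\alpha$ be a cone whose interior lies in the cone over $A$, and let $O_\alpha$ be its orbit. Choose a vertex $v_0\in N$ of $\bar A$. The substitution $x\mapsto t^{v_0}x$ turns the minimizing part of $f_j$ into $t^{\mu_j(v_0)}$ times its value at $t=1$. Hence
$$[\mathcal Y\cap O_\alpha](y-1)^{\dim\alpha}=[Z_A](y-1)^{\dim A+1}.$$
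Compare the coefficients of $q^e$ in $\zeta/(y-1)$ on the semistable model and on $\mathcal Y$. For $y>1$ we obtain
$$\sum_J[F_J^\circ](y-1)^{|J|-1}\sum_{\substack{k\in\mathbb Z_{>0}^J\\ \sum k_i=e}}y^{-\sum k_i\nu_i}=\sum_A[Z_A](y-1)^{\dim A}\sum_{v\in A\cap\frac1eN}y^{-e\varphi(v)}.\tag{7}$$

Let $y\to\infty$. No leading terms cancel, so comparing orders of growth for all $e$ gives the formula for $\min\nu_i=\operatorname{sl}\|\eta\|^2$.

Next put $y=\exp(\varepsilon/e)$ and let $e\to\infty$. Both sides of (7) are Riemann sums. The right side tends to $\Xi(\varepsilon)$. The left side tends to
$$\sum_i\chi(F_i^\circ)(1-\varepsilon\nu_i)+\varepsilon\sum_{i<j}\chi(F_{ij}^\circ)+O(\varepsilon^2).$$
Since $\sum\chi(F_i^\circ)=\chi$, Proposition 5 finishes the proof. ∎

## 5. Proof of Theorem 2

We show that
$$\Xi(\varepsilon)=\int_Yc(\Omega^1_Y)\,e^{\varepsilon H}.\tag{8}$$
Converting polyhedral integrals into intersection numbers on the mirror is the method used for periods in [AGIS].

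Write $J\subset I$ for a cone of the fan of $P$, $V_J$ for its orbit closure, and $\operatorname{mult}J$ for its multiplicity. Put $J_j=J\cap I_j$. Consider the polyhedron
$$\Pi_\lambda=\{(v,s)\in N_{\mathbb R}\times\mathbb R_{\ge0}^r:\ \lambda_i+\langle b_i,v\rangle+s_j\ge0\text{ for all }j\text{ and }i\in I_j\}.$$
Its slice at $s$ is the polytope of the ample class $H+\sum s_jL_j$. So its faces are indexed by pairs $(J,K)$, where $J$ is a cone and $K=\{j:s_j=0\}$.

Put $n_j=|J_j|+1$ if $j\in K$, and $n_j=|J_j|$ otherwise. The map $v\mapsto(v,-\mu(v))$ identifies the cells with the open faces for which all $n_j\ge1$. It preserves lattice measures and turns $\varphi$ into $\sum s_j$.

**Euler characteristics.** On the cell $(J,K)$, the minimizing monomials correspond to the vectors $(b_i,\mathbf e_j)$ for $i\in J_j$, and $(0,\mathbf e_j)$ for $j\in K$, in $M\oplus\mathbb Z^r$. Since the $L_j$ are Cartier, an integral shear takes these to $(b_i,0)$ and $(0,\mathbf e_j)$. So they are linearly independent and span a lattice of index $\operatorname{mult}J$ in its saturation.

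Hence assumption 1 holds. Moreover $Z_A$ is an étale cover, of degree $\operatorname{mult}J$, of the product over $j$ of the varieties $\{u_1+\dots+u_{n_j}=0\}\subset(\mathbb C^*)^{n_j}/\mathbb C^*$. Thus
$$\chi(Z_A)=\operatorname{mult}J\prod_jp(n_j),\qquad p(0)=p(1)=0,\quad p(k)=(-1)^k\ \ (k\ge2).$$
Assumption 2 is clear. The transversality of $\mathcal Y$ in §4 uses only assumption 1, and it shows that $Z_a$ is nondegenerate for general $t$. So assumption 3 holds too.

**Integrals.** The slice at $s$ of the face $(J,K)$ has volume $\int_{V_J}\exp(H+\sum s_jL_j)$. Integrating over the $s_j$ with $j\notin K$ gives
$$\varepsilon^{\dim A}\int_Ae^{-\varepsilon\varphi}=\int_{V_J}e^{\varepsilon H}\prod_{j\notin K}\frac1{1-L_j}.$$
Summing over $K$, we get
$$\Xi=\sum_J\operatorname{mult}J\int_{V_J}e^{\varepsilon H}\prod_j\psi_j,\qquad \psi_j=\begin{cases}0&|J_j|=0,\\ 1&|J_j|=1,\\ (-1)^{|J_j|}\dfrac{L_j}{1-L_j}&|J_j|\ge2.\end{cases}$$

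We compare this with
$$\Xi'=\sum_J(-1)^{|J|}\operatorname{mult}J\int_{V_J}e^{\varepsilon H}\prod_j\frac{L_j}{1-L_j}.$$
Suppose $J_j=\emptyset$, $i\in I_j$, and $J\cup i$ is a cone. Since $L_j$ is Cartier, some integral linear form equals $1$ on $b_i$ and vanishes on $J$. Hence $\operatorname{mult}(J\cup i)=\operatorname{mult}J$ and $L_j\cdot V_J=\sum_{i\in I_j}V_{J\cup i}$.

In both sums, group the cones according to the cone $J'$ obtained by deleting all one-element parts $J_j$. An index $j$ with $J'_j=\emptyset$ then contributes the factor $L_j$ to $\Xi$, and $(1-L_j)\cdot L_j/(1-L_j)=L_j$ to $\Xi'$. The other factors agree. Hence $\Xi=\Xi'$.

If $Y$ avoids $\operatorname{Sing}P$, the terms of $\Xi'$ with $\operatorname{mult}J>1$ vanish. The others add up to $\int_Ye^{\varepsilon H}\prod(1-D_i)/\prod(1-L_j)$. This proves (8).

Finally, $Y\ne\emptyset$ gives $L_1\cdots L_r\neq0$, so some cone $J$ meets every $I_j$. On the cell $(J,\{1,\dots,r\})$ we have $Z_A\ne\emptyset$ and $\varphi=0$. Since $\varphi\ge0$ everywhere, $\operatorname{sl}\|\eta\|^2=0$. Theorem 2 now follows from Theorem 6 and the first two coefficients of (8). ∎

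## 6. Proof of Theorem 3

### Step 1. The smooth model

Let $\Sigma$ be a nonempty proper subset of $\{1,\dots,r\}$. The vectors $b_i$ with $i\in\bigcup_{j\in\Sigma}I_j$ span a cone of $P$. For $j\in\Sigma$, the Cartier divisor $L_j$ gives an integral linear form with values in $(0,1)$ on the relative interior of $\sum_{j\in\Sigma}\nabla_j$. So this polytope has no relative interior lattice point. The Koszul complex and the toric fact in §3, Step 3, then give $H^0(\mathcal O_{X_z})=\mathbb C$. This proves connectedness, which suffices when $n\le3$.

Now let all $w_i=1$. The cones of the normal fan of $\nabla$ are lattice-isomorphic projections of faces of the cone $\Pi_0$ of §5. In the coordinates $y_i=\langle b_i,v\rangle+s_j$,
$$\Pi_0=\Big\{(y,s)\ge0:\ \sum y_i=\sum d_js_j\Big\}.$$
Use the partial sums $p_k=y_1+\dots+y_k$. The section $\sum s_j=1$ is then given by $s$ in the standard simplex and $0\le p_1\le\dots\le p_{m-1}\le\sum d_js_j$.

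This is a Nakajima polytope: it is built from a point by repeatedly adding a coordinate bounded between $0$ and a nonnegative integral affine function. Such polytopes have regular unimodular triangulations [DHZ]. The induced subdivision of the normal fan is smooth and projective. It is crepant because its generators satisfy $\sum s_j=1$.

### Step 2. Singular fibres

Put $u_i=a_ix^{b_i}$. Then $Z_z$ is a fibre of the function $z=\prod u_i^{w_i}$ on
$$\mathcal P=\Big\{u\in(\mathbb C^*)^m:\ \sum_{i\in I_j}u_i=1\text{ for all }j\Big\}.$$
The only linear relation among the vectors $(b_i,\mathbf e_j)$ and $(0,\mathbf e_j)$ involves all of them. So every proper initial system has independent exponents. Hence, for all $z\in\mathbb C^*$, $X_z$ meets the same boundary orbits, and does so transversally.

The function $z$ has exactly one critical point on $\mathcal P$, namely $u_i=w_i/d_j$. It is nondegenerate because $\sum w_i\log u_i$ is strictly concave on the positive real locus. So the total space over $\mathbb C^*$ is smooth, and the only singular fibre is $X_{z_c}$, which has one node.

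### Step 3. A period

Choose $i_j\in I_j$ for each $j$, and use the other $n+1$ variables as coordinates on $\mathcal P$. Then $\eta\wedge dz/z=\pm\prod_j u_{i_j}^{-1}\bigwedge du_i/u_i$.

Near the origin of these coordinates, $z$ becomes a monomial after one coordinate is multiplied by a unit. A small torus is therefore fibred by $z$ into a single-valued flat family of $n$-cycles. The $k$-th Laurent coefficient of the period over these cycles is, up to a fixed factor, the constant term of $z^{-k}\prod_j u_{i_j}^{-1}$. By the multinomial expansion, the period is proportional to
$$I_0(z)=\sum_{k\ge0}\frac{\prod_j(d_jk)!}{\prod_i(w_ik)!}\,z^k.$$

Since $Y$ avoids $\operatorname{Sing}P$, each integer greater than $1$ divides at most $r$ of the weights. Cancelling in the ratio of consecutive coefficients shows that $I_0$ is annihilated by
$$\mathcal D=\theta^{n+1}-\frac z{z_c}\prod_{l=0}^n(\theta+\alpha_l).$$
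Here the $\alpha_l$ lie in $(0,1)$ and are symmetric about $1/2$. This operator has irreducible monodromy [BH, Proposition 3.3]. Its exponents are all $0$ at $z=0$. At $z_c$ they are $0,\dots,n-1$ and $(n-1)/2$.

### Step 4. Hodge bundles

The cohomology of the family is a direct sum of irreducible polarized complex variations of Hodge structure [De, Proposition 1.13]. The line $H^{n,0}$ lies in one summand $\mathbb V$. Taking periods of $\eta$ identifies $\mathbb V^\vee$ with an irreducible local system of functions containing $I_0$, hence with the solutions of $\mathcal D$.

The monodromy of $\mathbb V$ at $z_c$ is nontrivial, since $\mathbb V$ is irreducible of rank greater than one. By Picard–Lefschetz, the monodromy at $z_c$ minus the identity has rank at most one on the total cohomology. It follows that $\mathbb V$ is real and that all other summands extend to $\mathbb C^*$. Those summands therefore have rank one, and their Hodge metrics are flat.

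The sections $\theta^k\eta\in F^{n-k}$, for $0\le k\le n$, form a frame of $\mathbb V$ on $\mathbb C^*\setminus\{z_c\}$. Hodge symmetry gives $\operatorname{rk}F^{n-k}\mathbb V+\operatorname{rk}F^{k+1}\mathbb V=n+1$. So all Hodge numbers of $\mathbb V$ equal $1$, and the $\eta_k$ are frames of its Hodge bundles.

By duality, $\log(\|\eta_k\|\,\|\eta_{n-k}\|)$ is harmonic. Hence (F1) shows that
$$u=\log\tau-\tfrac\chi{12}\log\|\eta\|^2+(-1)^n\sum_{k<n/2}(n-2k)\log\|\eta_k\|^2$$
is harmonic on $\mathbb C^*\setminus\{z_c\}$.

### Step 5. Proof of (a)

We have $\|\eta\wedge\theta\eta\wedge\dots\wedge\theta^k\eta\|=\prod_{l\le k}\|\eta_l\|$. The flat coordinates of this wedge are Wronskians of $k+1$ solutions of $\mathcal D$.

At $0$, the Frobenius solutions have leading terms $(\log z)^l$. So these Wronskians are bounded by powers of $|\log z|$, and the Wronskian of the first $k+1$ solutions has a nonzero limit.

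At $z_c$, put $t=z-z_c$. There are holomorphic solutions of orders $0,\dots,n-1$. There is one further solution $t^{(n-1)/2}(g_1+g_2\log t)$, with $g_1,g_2$ holomorphic. So for $k\le(n-1)/2$ the Wronskians are $O(|\log t|)$, and one of them has a nonzero limit.

By (F2), $\operatorname{sl}\|\eta_k\|=0$ at both points for $k<n/2$. Apply Theorem 2 at $0$, with $\sum\lambda_iw_i=1$, and (F3) at $z_c$. They show that
$$u-(-1)^{n+1}\Big(\frac{c_Y}{12}\log|z|^2+\frac{n+1-3\epsilon_n}{24}\log|1-z/z_c|^2\Big)$$
is $o(|\log|t||)$ at both punctures, so it extends harmonically to $\mathbb C$. It is $O(\log|z|)$ at infinity, because $\tau$ has finite slope and $\mathcal D$ is regular singular. Hence it is constant, which proves (a).

### Step 6. Proof of (b)

Define flat sections $\gamma_0,\dots,\gamma_n$ of $\mathbb V^\vee$ by
$$\sum_{k=0}^n\varepsilon^k\int_{\gamma_k}\eta=\sum_{d\ge0}z^{d+\varepsilon}\,\frac{\prod_j\prod_{l=1}^{d_jd}(d_j\varepsilon+l)}{\prod_{l=1}^d(\varepsilon+l)^m}\pmod{\varepsilon^{n+1}}.$$
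The mirror coordinate is $Q=\exp\big(\int_{\gamma_1}\eta\big/\int_{\gamma_0}\eta\big)$. Put
$$\tilde\eta_0=\eta/I_0,\qquad I_k=\int_{\gamma_k}\theta\tilde\eta_{k-1},\qquad\tilde\eta_k=\theta\tilde\eta_{k-1}/I_k.$$
Then $\int_{\gamma_l}\tilde\eta_k=\delta_{kl}$ for $l\le k$. As in [EFM3], $\|\tilde\eta_k\|$ means the norm of the class in $H^{n-k,k}$. This class is $\eta_k/(I_0\cdots I_k)$.

The section $\tilde\eta_k$ lies in the step $W_{2(n-k)}$ of the monodromy weight filtration, and it is flat in the graded quotient. So its cup product with $\tilde\eta_{n-k}$ is constant, and $\|\tilde\eta_k\|\,\|\tilde\eta_{n-k}\|$ is constant. Therefore
$$\prod_{k<n/2}\|\tilde\eta_k\|^{n-2k}=C\prod_{k=0}^n\|\tilde\eta_k\|^{n-k}.$$

Substitute in (a), using $\sum_{p\le k<n/2}(n-2k)=\big((n+1-2p)^2-\epsilon_n\big)/4$ and $\chi=(-1)^n\chi(Y)$. We obtain the formula in (b), with $F_1^A$ replaced by
$$F=-\frac{c_Y}{24}\log z+\frac{\chi(Y)}{24}\log I_0-\frac{n+1-3\epsilon_n}{48}\log\Big(1-\frac z{z_c}\Big)-\sum_{0\le p<n/2}\frac{(n+1-2p)^2-\epsilon_n}{8}\log I_p .$$
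The recursion above is the one defining Popa's series $I_p$. Her theorem [Po, Theorem 1] states that
$$\sum_{d\ge1}N_1^dQ^d=F+\frac{c_Y}{24}\log Q .$$
Hence $F=F_1^A$. ∎
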